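\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\P{{\mathbb P}}
\def\L{{\mathbb L}}\def\V{{\mathbb V}}\def\bO{{\mathbb O}}
\def\G{{\Gamma}}\def\M{{\mathcal M}}\def\cC{{\mathcal C}}\def\cG{{\mathcal G}}
\def\U{{\mathcal U}}\def\O{{\mathcal O}}
\def\u{{\mathfrak u}}\def\p{{\mathfrak p}}
\newcommand{\Gr}{\operatorname{Gr}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Out}{\operatorname{Out}}\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\theoremstyle{remark}
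\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Quadratic presentations and the K\"ahler property]{On quadratic presentations and the K\"ahler property for finite index subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no finite index subgroup of a genus three mapping class group or Torelli group is a K\"ahler group, because its relative completion is never quadratically presented. Hain \cite{hain_g3} had shown this for the subgroups containing the Johnson subgroup. In genus $g\ge4$, with at most one marked point, we prove the opposite statement about presentations. For every finite index subgroup of the mapping class group and every polarizable variation of Hodge structure, the second cohomology is pure and the relative completion is quadratically presented. This extends results of Hain and Kabanov for symplectic coefficients. The genus three obstruction is the bracket of two separating twists, which Luo and Watanabe \cite{lw} used for the Birman exact sequence.
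\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Write $\G_{g,n}$ for the mapping class group of a closed oriented surface $S_g$ of genus $g$ with $n$ marked points. It acts on $H=H_1(S_g;\C)$ through a representation $\rho:\G_{g,n}\to\Sp(H)$, whose kernel is the Torelli group $T_{g,n}$. A group is \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold. Every relative completion of a K\"ahler group is quadratically presented \cite{dgms,gm,simpson,pridham}. Moduli spaces of curves are not compact, so a mapping class group may or may not pass this test.

Veliche \cite{veliche} showed that genus two mapping class groups are not K\"ahler. Kabanov \cite{kabanov} proved that the second cohomology of $\M_g$ with symplectic coefficients is pure for $g\ge6$, and Hain \cite{hain_inf} deduced that the completion of $\G_{g,n}$ relative to $\rho$ is quadratically presented in that range. In \cite{hain_g3}, Hain extended the quadratic presentation to $g\ge4$ and found cubic relations for $g=3$. He concluded that a finite index subgroup of $\G_{3,n}$ or $T_{3,n}$ is not K\"ahler, provided that it contains the Johnson subgroup. More recently, Gaifullin \cite{gai1,gai2} proved that $H_2(T_g;\Z)$ is finitely generated for $g\ge3$, and that $H_2(T_g;\Q)$ is an algebraic representation for $g\ge4$.

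These results leave open what happens for an arbitrary finite index subgroup, and for representations that are nontrivial on the Torelli group. Hain's hypothesis ensures that the completion of the subgroup is the same as that of the whole group. Without it, the completion could have more generators, and a cubic relation could then follow from quadratic ones. We treat all finite index subgroups by arguments that do not require knowing the generators. The first result settles the K\"ahler problem in genus three.

\begin{bigtheorem}\label{thm three}
Suppose that $n\ge0$ and that $\G$ is a finite index subgroup of $\G_{3,n}$ or of $T_{3,n}$. Then the completion of $\G$ relative to $\rho$ is not quadratically presented. Consequently, no group commensurable with $\G_{3,n}$ or $T_{3,n}$ is K\"ahler.
\end{bigtheorem}

By a \emph{variation} we mean a polarizable variation of $\Q$-Hodge structure whose local monodromies at infinity are quasi-unipotent. The last condition is automatic when the monodromy preserves a lattice. Let $\M_\G$ be the quotient of Teichm\"uller space by a finite index subgroup $\G$ of $\G_{g,n}$. Variations on $\M_\G$ include the rational representations of $\G$ with finite image, the symplectic local systems, and the Prym local systems formed by the homology of finite covers of the universal curve. The second result shows that the failure in Theorem \ref{thm three} is confined to genus three.

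\begin{bigtheorem}\label{thm four}
Suppose that $g\ge4$, that $n\in\{0,1\}$, and that $\G$ is a finite index subgroup of $\G_{g,n}$. Let $\V$ be a variation of weight $w$ on $\M_\G$. Then:
\begin{enumerate}
\item $H^k(\M_\G,\V)$ is pure of weight $w+k$ for $k\le2$;
\item the completion of $\G$ relative to the monodromy representation of $\V$ is quadratically presented.
\end{enumerate}
\end{bigtheorem}

For $\G=\G_g$, symplectic $\V$ and $g\ge6$, part (1) is Kabanov's theorem. Part (2) gives a version of the Goldman--Millson theorem for mapping class groups.

\begin{bigcorollary}\label{cor def}
Let $\G$ and $\V$ be as in Theorem \ref{thm four}, and let $V$ be the complexified monodromy representation of $\V$. A class $\xi\in H^1(\G,\End V)$ is tangent to a deformation of $V$ over $\C[[t]]$ if and only if $[\xi,\xi]=0$ in $H^2(\G,\End V)$. Moreover, $\G$ is $1$-formal.
\end{bigcorollary}

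We do not decide whether $\G_g$ is K\"ahler for $g\ge4$. Theorem \ref{thm four} says that the method of \cite{hain_g3} cannot decide it, for any finite index subgroup and any variation.

The idea behind Theorem \ref{thm three} comes from the work of Luo and Watanabe \cite{lw} on the Birman exact sequence
$$
1\to\pi_1(S_g)\to\G_{g,1}\to\G_g\to1.
$$
For $g\ge4$, its graded Lie algebra version fails to split already in weight $-2$. They point out that this obstruction is missing for $g=3$, because $\Lambda^2(\Lambda^3_0H)$ has no copy of $\Lambda^2_0H$. They replace it with an obstruction in weight $-4$, found by Watanabe \cite{wat} in the hyperelliptic mapping class group. We use both halves of this observation. If the completion of $\G$ had only quadratic relations, the vanishing of the first obstruction would produce a splitting in all weights. The second obstruction forbids this. It involves only two commuting separating twists, and every finite index subgroup contains powers of both.

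The proof of Theorem \ref{thm four} runs as follows. As in \cite{kabanov}, the Satake compactification shows that an impure class in $H^2$ must be nonzero on the link of the locus of curves with an elliptic tail. This link is the unit tangent bundle of a curve of genus $g-1$. When $g-1\ge3$, that curve moves in a complete family. The link then sits inside the link of a three-dimensional cone, and the decomposition theorem for this cone forces the class to vanish on it.

\section{The mapping class groups and separating twists}
The Dehn twist about a simple closed curve $c$ is written $\tau_c$. The next lemma is a form of the Euler class argument of Putman \cite{putman}. See also \cite{chen_salter}.

\begin{lemma}\label{commutator}
Suppose that $g\ge3$, and that $c$ bounds a genus one subsurface containing no marked point. If $G$ is a finite index subgroup of $T_{g,n}$, then a positive power of $\tau_c$ lies in $[G,G]$.
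\end{lemma}
\begin{proof}
Collapse the subsurface to a point $x_0$. The result is a closed surface $\Sigma$ of genus $g-1$ with $n+1$ marked points. Let $F\subset\Sigma^{n+1}$ be the space of ordered configurations of distinct points $(x_0,\dots,x_n)$, and let $F^+\to F$ be the circle bundle of tangent directions at $x_0$. Pushing the subsurface and the marked points defines a homomorphism $\pi_1(F^+)\to T_{g,n}$ that takes the fiber to $\tau_c^{\pm1}$.

The kernel of $H^2(\Sigma^{n+1};\Q)\to H^2(F;\Q)$ is spanned by the classes of the diagonals. Their K\"unneth components of type $H^1\otimes H^1$ are linearly independent. The Euler class of $F^+$ is $4-2g$ times the class of a point in the $x_0$ factor, and it has no such component. So it is nonzero in $H^2(F;\Q)$.

The preimage of $G$ defines a finite cover of $F^+$. This cover is a circle bundle over a finite cover of $F$, and by transfer its rational Euler class is nonzero. By the Gysin sequence, its fiber has finite order in $H_1$. The lemma follows.
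\end{proof}

\section{Moduli spaces of curves with an elliptic tail}\label{sec moduli}
Suppose that $g\ge3$. Let $M=\M_g[3]$ be the moduli space of smooth curves with a level $3$ structure. Let $M^+$ be the moduli space of stable curves with a level $3$ structure that are either smooth, or consist of two smooth components of genera $g-1$ and $1$ meeting in one node. Both are smooth quasi-projective varieties, and $D=M^+\setminus M$ is a smooth divisor.

Each component of $D$ is isomorphic to $\cC_{g-1}[3]\times\M_{1,1}[3]$, where $\cC_{g-1}[3]$ is the universal curve over $\M_{g-1}[3]$. Forgetting the node gives a smooth projective family of curves
$$
p:D\to Z,
$$
where $Z$ is a disjoint union of copies of $\M_{g-1}[3]\times\M_{1,1}[3]$. The normal bundle of $D$ is the tensor product of the tangent lines of the two branches at the node.

For $Y\subset D$, let $E_Y$ be the restriction to $Y$ of the normal circle bundle of $D$. A tubular neighborhood gives a map $E_Y\to M$, well defined up to homotopy. For $z\in Z$ we write $E_z$ for $E_{p^{-1}(z)}$.

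\begin{proposition}\label{lefschetz}
Suppose that $g\ge3$.
\begin{enumerate}
\item There is a smooth connected projective curve $B\subset M$ such that the pair $(M,B)$ is $1$-connected.
\item There is a smooth projective surface $X\subset M^+$ that meets $D$ transversally in finitely many fibers of $p$, and such that the pair $(M,X\setminus D)$ is $2$-connected.
\end{enumerate}
\end{proposition}
\begin{proof}
The period map extends to a morphism $t$ from $\overline M_g$ to the Satake compactification of $\mathcal A_g$, which we embed in some $\P^r$. It sends a stable curve to the Jacobian of its normalization \cite{namikawa}.

Consider the singular stable curves whose normalization has components of positive genera $h_1,\dots,h_k$. Their image under $t$ has dimension $\sum d(h_i)$, where $d(1)=1$ and $d(h)=3h-3$ for $h\ge2$. We have $\sum h_i\le g$, and $h_1<g$ if $k=1$. Hence this dimension is at most $3g-6$, unless $k=2$ and $\{h_1,h_2\}=\{1,g-1\}$. In the exceptional case the dimension is $3g-5$, and stability forces the curve to be of the type parametrized by $D$.

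We also write $t$ for the induced map $M^+\to\P^r$. By the Torelli theorem, it is quasi-finite on $M$, and on $D$ it is the composition of $p$ with a quasi-finite map. Let $B$ and $X$ be the preimages in $M^+$ of general linear subspaces of codimensions $3g-4$ and $3g-5$. By the dimension count, both are projective, $B$ misses $D$, and $X\cap D$ is a finite union of fibers of $p$. Bertini's theorem gives smoothness and transversality.

Finally, we apply the Lefschetz theorem of Goresky and MacPherson \cite[Part II, \S1.2]{smt}. It states that if a smooth connected variety of dimension $m$ maps quasi-finitely to $\P^r$, then it forms an $(m-c)$-connected pair with the preimage of a general linear subspace of codimension $c$.
\end{proof}

\section{Relative completion}
\subsection{Quadratic presentations}
Let $R$ be a reductive group over $\C$, and let $\G\to R$ be a homomorphism with Zariski dense image. The \emph{completion of $\G$ relative to $R$} is a proalgebraic extension
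$$
1\to\U\to\cG\to R\to1
$$
with $\U$ prounipotent, together with a lift $\G\to\cG$, which is universal among all such lifts. The completion relative to a representation means the completion relative to the Zariski closure of its image. In Theorem \ref{thm three} this closure is either $\Sp(H)$ or the trivial group.

Let $\u$ be the Lie algebra of $\U$, with lower central series $L^\bullet\u$. It is an inverse limit of finite dimensional Lie algebras, and all constructions involving it are understood in the continuous sense. For each finite dimensional $R$-module $V$ there are natural maps
\begin{equation}\label{comparison}
\Hom_R(H_k(\u),V)\to H^k(\G,V).
\end{equation}
They respect products, and they are bijective for $k=1$ and injective for $k=2$ \cite[\S3.2]{hain_modular}.

The completion is \emph{quadratically presented} if
$$
\u\cong\L(A)^\wedge/(Q),\qquad A=H_1(\u),\quad Q\subset\Lambda^2A,
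$$
where $\L(A)^\wedge$ is the completed free Lie algebra on $A$. In this case $\Gr^\bullet_L\u\cong\L(A)/(Q)$. For trivial $R$, this is the condition that $\G$ be $1$-formal.

\begin{theorem}[\cite{simpson,pridham}]\label{kahler}
Every relative completion of a K\"ahler group is quadratically presented.
\end{theorem}

Pridham \cite{pridham} proves this for the full proalgebraic completion, with a presentation that is equivariant under the proreductive quotient. The completion relative to $R$ is obtained by killing the nontrivial isotypic components of the space of generators under the kernel of the map to $R$. The resulting presentation is again quadratic.

\subsection{Hodge theory}
Let $\V$ be a variation of weight $w$ on a smooth variety $U$. By Saito \cite{saito_mhm}, $H^k(U,\V)$ carries a functorial mixed Hodge structure (MHS) with weights $\ge w+k$. The group $H^k_c(U,\V)$ carries one with weights $\le w+k$, and $H^k_c\to H^k$ is a morphism of MHS. In particular, $H^k(U,\V)$ is pure when $U$ is projective. On the orbifold $\M_\G$, we define the MHS by taking invariants in the cohomology of a smooth Galois cover.

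The Zariski closure $R$ of the monodromy group of $\V$ is reductive. Let $\bO$ be the local system on $U$ with fiber $\O(R)$. It is a union of variations of weight $0$.

\begin{theorem}[{Hain \cite[\S13]{hain_hodge}, \cite{hain_modular}}]\label{hain mhs}
Let $\cG$ be the completion of $\pi_1(U)$ relative to $R$. Then $\O(\cG)$ is a Hopf algebra in the category of ind-MHS, with $W_{-1}\O(\cG)=0$ and $W_0\O(\cG)=\O(R)$. The natural map $H^k(\u)\to H^k(U,\bO)$ is a morphism of MHS. It is bijective for $k=1$ and injective for $k=2$.
\end{theorem}

The following consequence is the argument used in \cite{hain_inf}.

\begin{proposition}\label{pure quad}
Suppose that $H^k(U,\mathbb W)$ is pure of weight $k$ for $k=1,2$ and for every variation $\mathbb W$ of weight $0$ on $U$. Then $\cG\cong R\ltimes\U$, and $\u$ has an $R$-equivariant quadratic presentation.
\end{proposition}
\begin{proof}
Deligne's splitting of the weight filtration is compatible with tensor products, so it identifies the Hopf algebra $\O(\cG)$ with its associated graded. This gives $\cG\cong R\ltimes\U$ and an $R$-equivariant isomorphism $\u\cong\prod_m\Gr^W_m\u$.

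By Theorem \ref{hain mhs}, $H_1(\u)$ is pure of weight $-1$ and $H_2(\u)$ is pure of weight $-2$. Since $\Gr^W_\bullet$ is exact, the same holds for the homology of $\Gr^W_\bullet\u$. A minimal presentation of a negatively graded Lie algebra has generators $H_1$ and relations $H_2$. So the generators have weight $-1$ and the relations are quadratic.
\end{proof}

\section{The derivation Lie algebra in genus three}
Let $\p$ be the Malcev Lie algebra of $\pi_1(S_g)$ over $\C$, with $W_{-m}\p=L^m\p$. Fix a symplectic basis $a_i,b_i$ of $H$, and set $\theta=\sum a_i\wedge b_i$. We identify $\Lambda^2H$ with the degree two part of $\L(H)$.

We recall some facts from \cite[\S\S8--10]{hain_inf}. The Lie algebra $\p$ is isomorphic to the completion of $\Gr^W_\bullet\p=\L(H)/(\theta)$, and this graded Lie algebra has trivial center. Write $\Der_{-m}\p$ for its derivations of weight $-m$, and $\Out\Der_{-m}\p$ for the quotient by the inner ones. Let $V(\lambda)$ be the irreducible $\Sp(H)$-module with highest weight $\lambda$. For $g\ge3$,
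\begin{equation}\label{der}
\Der_{-1}\p=V(\lambda_3)\oplus V(\lambda_1),\qquad
\Der_{-2}\p=V(2\lambda_2)\oplus V(\lambda_2).
\end{equation}
In each case the second summand consists of the inner derivations.

For the rest of this section $g=3$. Then $\Lambda^2V(\lambda_3)=V(2\lambda_2)\oplus V(0)$, of dimension $91=90+1$. By Schur's lemma,
\begin{equation}\label{no inner}
[V(\lambda_3),V(\lambda_3)]\subset V(2\lambda_2).
\end{equation}

Let $P\subset H$ be a symplectic plane. Set $\theta_P=u\wedge v$, where $u,v$ is a basis of $P$ with $\langle u,v\rangle=1$. Define $\delta_P\in\Der_{-2}\p$ by
$$
\delta_P(x)=[\theta_P,x]\quad(x\in P),\qquad \delta_P(x)=0\quad(x\in P^\perp).
$$
Let $\delta_P^\circ$ be its component in $V(2\lambda_2)$. The following is the weight $-4$ obstruction of \cite[Thm.~6.14]{wat} and \cite[\S7]{lw}. We give a direct proof of the form that we need.

\begin{proposition}\label{bracket}
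If $P_1$ and $P_2$ are orthogonal symplectic planes, then $[\delta^\circ_{P_1},\delta^\circ_{P_2}]\ne0$.
\end{proposition}
\begin{proof}
The inner component of $\delta_P$ is invariant under $\Sp(P)\times\Sp(P^\perp)$. The invariants of this group in $\Lambda^2H/\langle\theta\rangle$ are spanned by $\theta_P$. Since $\Sp(H)$ is transitive on symplectic planes, there is a constant $\kappa$, independent of $P$, with
$$
\delta_P^\circ=\delta_P-\kappa\ad\theta_P.
$$

We first show that $\kappa\ne0$. For $\omega\in\Lambda^2H$, define $q_\omega\in\End H$ by linearity from $q_{u\wedge v}(x)=\langle x,v\rangle u-\langle x,u\rangle v$. Then $q_\theta$ is the identity, and $q_{\theta_P}$ is the projection onto $P$. Define
$$
\beta:\Sym^2(\Lambda^2H)\to\Hom(H,\L_3(H)),\qquad
\beta(\omega\cdot\omega')=\tfrac12\big(\ad\omega\circ q_{\omega'}+\ad\omega'\circ q_\omega\big).
$$
If we use the pairing to identify the target with $H\otimes\L_3(H)$, then $\beta$ is $\GL(H)$-equivariant. The source is the sum of the irreducible $\GL(H)$-modules $\mathbb S_{(2,2)}H$ and $\Lambda^4H$, and the target contains no copy of $\Lambda^4H$. Hence the image of $\beta$ is irreducible, and it is spanned by the elements $\beta(\omega^2)$ with $\omega$ decomposable. By scaling and continuity, it is spanned by the elements $\beta(\theta_P^2)$.

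Now reduce modulo the ideal $(\theta)$. Then $\beta(\theta_P^2)$ becomes $\delta_P$, and $\beta(\theta\cdot\omega)$ becomes $\frac12\ad\omega$. So the span of the $\delta_P$ contains nonzero inner derivations. It is therefore not contained in $V(2\lambda_2)$, and $\kappa\ne0$.

The derivations $\delta_{P_1}$ and $\delta_{P_2}$ commute, and $\delta_{P_1}(\theta_{P_2})=\delta_{P_2}(\theta_{P_1})=0$. It follows that
$$
[\delta^\circ_{P_1},\delta^\circ_{P_2}]=\kappa^2\ad[\theta_{P_1},\theta_{P_2}].
$$
Since the center is trivial, it remains to check that $[\theta_{P_1},\theta_{P_2}]\ne0$ in $\L(H)/(\theta)$. We may assume that $P_i=\langle a_i,b_i\rangle$. Let $e,f,h$ be the standard basis of $\mathfrak{sl}_2$, and send
$$
(a_1,b_1)\mapsto(e,f),\qquad(a_2,b_2)\mapsto(h/2,\,e),\qquad(a_3,b_3)\mapsto(f-h/2,\,e).
$$
The three brackets $[a_i,b_i]$ go to $h$, $e$ and $-h-e$, so $\theta$ goes to $0$. The element $[\theta_{P_1},\theta_{P_2}]$ goes to $2e\ne0$.
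\end{proof}

\section{The cohomology of links}
\subsection{Nilpotent orbits}
We return to the notation of \S\ref{sec moduli}. Let $\V$ be a variation on $M$, let $Y\subset D$ be a compact complex submanifold, and let $N$ be the restriction to $Y$ of the normal bundle of $D$. Fix a hermitian metric on $N$, and let $N_\epsilon$ be the open disc bundle of radius $\epsilon$. The space $N_\epsilon\setminus Y$ retracts onto a copy of $E_Y$, so $\V$ induces a local system on it.

\begin{lemma}\label{orbit}
For small $\epsilon$, this local system on $N_\epsilon\setminus Y$ underlies a variation.
\end{lemma}
\begin{proof}
Choose local coordinates $(y,s)$ on $M^+$ with $D=\{s=0\}$, and write $s=e^{2\pi i\zeta}$. Let $\Phi(y,\zeta)$ be the lifted period map of $\V$. Let $\gamma$ be the monodromy around $D$, and let $\nu$ be the logarithm of its unipotent part. Schmid's nilpotent orbit theorem \cite[Thm.~4.12]{schmid} gives the following. The limit
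$$
\Psi(y)=\lim_{\operatorname{Im}\zeta\to\infty}e^{-\zeta\nu}\Phi(y,\zeta)
$$
exists in the compact dual, is holomorphic in $y$, and is fixed by the semisimple part of $\gamma$. The map $(y,\zeta)\mapsto e^{\zeta\nu}\Psi(y)$ is horizontal. It takes values in the period domain when $\operatorname{Im}\zeta$ is large, locally uniformly in $y$.

If $s$ is replaced by $u(y,s)s$ for a unit $u$, then $\Psi(y)$ is multiplied by $\exp(-\nu\log u(y,0)/2\pi i)$. The linear coordinate on the normal bundle is multiplied by $u(y,0)$, and the two changes cancel. So the maps $e^{\zeta\nu}\Psi(y)$ glue to a variation on a punctured neighborhood of the zero section of the normal bundle, with the stated local system. Now restrict to the compact set $Y$.
\end{proof}

\subsection{Cones}
The next lemma is the topological form of the semipurity of links (compare \cite{durfee_saito}).

\begin{lemma}\label{cone}
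Let $Y$ be a smooth connected projective variety of dimension $d-1\ge1$, and let $N$ be a line bundle on $Y$ whose dual is ample. Let $\V$ be a variation on $N_\epsilon\setminus Y$, and let $j$ be the inclusion of this set in $N_\epsilon$. Then the restriction map
$$
H^k(N_\epsilon,j_*\V)\to H^k(N_\epsilon\setminus Y,\V)
$$
is surjective for $k<d$, and it is zero for $k\ge d$.
\end{lemma}
\begin{proof}
Contracting the zero section gives a projective morphism of analytic spaces $f:N_\epsilon\to K$, where $K$ is a neighborhood of the vertex $o$ of an affine cone. It is an isomorphism over $K\setminus\{o\}$.

Since $Y$ is a smooth divisor, the intersection complex of $\V$ on $N_\epsilon$ is $j_*\V[d]$, where $j_*$ is the underived direct image. It underlies a polarizable Hodge module \cite[Thm.~3.21]{saito_mhm}. By the decomposition theorem for projective morphisms \cite[Thm.~5.3.1]{saito_mhp},
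$$
Rf_*j_*\V[d]\cong IC_K(\V)\oplus\mathcal F,
$$
with $\mathcal F$ supported at $o$. The summand $\mathcal F$ restricts to zero on $K\setminus\{o\}$. For the other summand we use the usual computation of the intersection cohomology of a cone with an isolated singularity. The group $IH^k(K,\V)$ maps isomorphically to $H^k(K\setminus\{o\},\V)$ for $k<d$, and it vanishes for $k\ge d$.
\end{proof}

\begin{proposition}\label{vanishing}
Suppose that $g\ge4$ and that $\V$ is a variation on $M$. Then the restriction map $H^2(M,\V)\to H^2(E_z,\V)$ is zero for every $z\in Z$.
\end{proposition}
\begin{proof}
The spaces $E_z$ are the fibers of the fiber bundle $E_D\to Z$. So the restrictions of a class in $H^2(M,\V)$ form a section of a local system on $Z$, and it suffices to treat one point in each component of $Z$.

Since $g-1\ge3$, Proposition \ref{lefschetz}(1) provides a smooth projective curve $B\subset\M_{g-1}[3]$. Fix $z'\in\M_{1,1}[3]$, and regard $B\times\{z'\}$ as a curve in the given component of $Z$. Let $Y\subset D$ be its preimage under $p$. Then $Y\to B$ is a smooth non-isotrivial family of curves over a complete base, and $N$ is dual to $\omega_{Y/B}$. This line bundle is ample on the surface $Y$ by Arakelov's theorem \cite{arakelov}.

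Choose $z\in B\times\{z'\}$, and put $C=p^{-1}(z)$. By Lemma \ref{orbit}, we may regard $\V$ as a variation on $N_\epsilon\setminus Y$, and by restriction on $N_\epsilon|_C\setminus C$. There is a commutative diagram
$$
\begin{array}{ccc}
H^2(N_\epsilon,j_*\V)&\longrightarrow&H^2(E_Y,\V)\\
\downarrow&&\downarrow\\
H^2(N_\epsilon|_C,j_*\V)&\longrightarrow&H^2(E_z,\V).
\end{array}
$$
The top map is surjective by Lemma \ref{cone} with $d=3$. The bottom map is zero by the same lemma with $d=2$. Hence the right vertical map is zero. The restriction from $M$ to $E_z$ factors through it.
\end{proof}

\begin{remark}
This is the only step that needs $g\ge4$. For $g=3$ there is no curve $B$, since the moduli space of genus two curves is affine.
\end{remark}

\section{Proofs of the main results}
\subsection{Proof of Theorem \ref{thm three}}
Let $R$ be the Zariski closure of $\rho(\G)$, and let $\cG$ be the completion of $\G$ relative to $R$. Through $\G\to\G_3$, the group $\G$ acts on $\p$ by outer automorphisms. The group of outer automorphisms of $\p$ that act on $H$ through $R$ is an extension of $R$ by a prounipotent group with Lie algebra $W_{-1}\Out\Der\p$. The universal property of $\cG$ therefore gives a homomorphism $\u\to W_{-1}\Out\Der\p$. It takes $L^m\u$ into $W_{-m}$, so it induces a map of graded Lie algebras
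$$
\phi:\Gr^\bullet_L\u\to\bigoplus_{m\ge1}\Out\Der_{-m}\p.
$$

Suppose that $\cG$ is quadratically presented, so that $\Gr^\bullet_L\u=\L(A)/(Q)$. We claim that $\phi$ lifts to $\bigoplus\Der_{-m}\p$. By \eqref{der}, there is a unique lift $s:A\to V(\lambda_3)\subset\Der_{-1}\p$ of $\phi|_A$. Extend it to a Lie algebra homomorphism on $\L(A)$. By \eqref{no inner}, $s(Q)$ lies in $V(2\lambda_2)$. Its image in $\Out\Der_{-2}\p$ is zero, because $Q$ is zero in $\Gr^2_L\u$. But $V(2\lambda_2)$ maps isomorphically to $\Out\Der_{-2}\p$, so $s(Q)=0$. Thus $s$ descends to a homomorphism
$$
s:\Gr^\bullet_L\u\to\bigoplus_{m\ge1}\Der_{-m}\p
$$
that lifts $\phi$ and satisfies $s(\Gr^2_L\u)\subset V(2\lambda_2)$.

Choose curves $c_1$ and $c_2$ bounding disjoint genus one subsurfaces without marked points. The homology groups of these subsurfaces are orthogonal symplectic planes $P_1,P_2\subset H$. The group $G=\G\cap T_{3,n}$ has finite index in $T_{3,n}$, and it maps into $\U$. By Lemma \ref{commutator}, there is $k>0$ such that both $\tau_{c_i}^k$ lie in $[G,G]$. The logarithms $x_i$ of their images in $\U$ therefore lie in $L^2\u$, and $[x_1,x_2]=0$ because the twists commute. The classes $\bar x_i\in\Gr^2_L\u$ then satisfy $[\bar x_1,\bar x_2]=0$ in $\Gr^4_L\u$.

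The twist $\tau_{c_i}$ is represented by an automorphism of $\pi_1(S_3)$ that conjugates the fundamental group of the genus one side by the boundary loop, and fixes that of the other side. The class of the boundary loop in $\Gr^W_{-2}\p$ is $\pm\theta_{P_i}$. Hence $\phi(\bar x_i)$ is the class of $\pm k\delta_{P_i}$. Since $s(\bar x_i)$ lies in $V(2\lambda_2)$, it equals $\pm k\delta^\circ_{P_i}$. We obtain
$$
0=s([\bar x_1,\bar x_2])=\pm k^2[\delta^\circ_{P_1},\delta^\circ_{P_2}],
$$
which contradicts Proposition \ref{bracket}. So $\cG$ is not quadratically presented.

By Theorem \ref{kahler}, $\G$ is not K\"ahler. A finite index subgroup of a K\"ahler group is K\"ahler, and the statement about commensurable groups follows. \qed

\subsection{Proof of Theorem \ref{thm four}}
We begin with (1). Passing to a normal subgroup of finite index embeds $H^k(\M_\G,\V)$ in the cohomology of the corresponding cover. So we may assume that $\G$ lies in the level $3$ subgroup of $\G_{g,n}$. Then $\M_\G$ is a finite \'etale cover of $M$ if $n=0$, and of $\cC_g[3]$ if $n=1$. Replacing $\V$ by its direct image, we may assume that $\M_\G$ is one of these two varieties.

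Suppose first that $n=0$. Let $B$ and $X$ be as in Proposition \ref{lefschetz}, and put $X^\circ=X\setminus D$. For $k\le1$, the group $H^k(M,\V)$ injects into $H^k(B,\V)$, which is pure of weight $w+k$.

For $k=2$, the group $H^2(M,\V)$ injects into $H^2(X^\circ,\V)$. The divisor $X\cap D$ is a union of fibers $p^{-1}(z_1),\dots,p^{-1}(z_r)$. By transversality, the boundary of its tubular neighborhood in $X$ is the disjoint union of the $E_{z_i}$. So there is an exact sequence
$$
H^2_c(X^\circ,\V)\to H^2(X^\circ,\V)\to\bigoplus_{i=1}^rH^2(E_{z_i},\V).
$$
By Proposition \ref{vanishing}, the image of $H^2(M,\V)$ is contained in the image of $H^2_c(X^\circ,\V)$, which has weights $\le w+2$. Morphisms of MHS are strict, so $H^2(M,\V)$ has weights $\le w+2$. It also has weights $\ge w+2$, since $M$ is smooth. This proves (1) for $n=0$.

Now suppose that $n=1$, and let $\pi:\cC_g[3]\to M$ be the projection. It is smooth and projective. By Saito's direct image theorem \cite{saito_mhp,saito_mhm}, $R^q\pi_*\V$ is a variation of weight $w+q$, and there is an isomorphism of MHS
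$$
H^k(\cC_g[3],\V)\cong\bigoplus_qH^{k-q}(M,R^q\pi_*\V).
$$
For $k\le2$, each summand is pure of weight $w+k$ by the case $n=0$.

For (2), choose a finite index normal subgroup $\G'$ of $\G$ that lies in the level $3$ subgroup. By Serre's construction, there is a simply connected smooth projective variety $W$ on which $\G/\G'$ acts freely. The smooth variety
$$
U=(\M_{\G'}\times W)/(\G/\G')
$$
has fundamental group $\G$, and $\V$ pulls back to it. Let $\mathbb W$ be one of the weight $0$ variations contained in $\bO$; it is pulled back from $\M_\G$. By (1) for $\G'$ and the K\"unneth formula, $H^k(U,\mathbb W)$ is pure of weight $k$ for $k\le2$. These are the only variations used in the proof of Proposition \ref{pure quad}, which therefore gives an equivariant quadratic presentation. \qed

\subsection{Proof of Corollary \ref{cor def}}
The vanishing of $[\xi,\xi]$ is the usual condition for a first order deformation to extend to second order, so it is necessary.

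Conversely, suppose that $[\xi,\xi]=0$. Write $\cG=R\ltimes\U$ and $\u=\L(A)^\wedge/(Q)$, equivariantly, with $Q\cong H_2(\u)$. By \eqref{comparison}, $\xi$ corresponds to an $R$-map $A\to\End V$. Up to a nonzero scalar, $[\xi,\xi]$ is the image under \eqref{comparison} of the composite
$$
Q\subset\Lambda^2A\to\Lambda^2\End V\xrightarrow{[\ ,\ ]}\End V.
$$
Since \eqref{comparison} is injective for $k=2$, this composite is zero. So $t\xi$ extends to an $R$-equivariant Lie algebra homomorphism $\u\to t\End(V)[[t]]$. Exponentiating it gives a homomorphism
$$
\G\to R\ltimes\U\to\GL(V[[t]]),
$$
which deforms $V$ and has first order term $\xi$.

The $1$-formality of $\G$ is Theorem \ref{thm four}(2) for the constant variation. \qed

\begin{thebibliography}{99}
\bibitem{arakelov} S.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Math. USSR Izv. 5 (1971).
\bibitem{chen_salter} L.~Chen and N.~Salter, \emph{The Birman exact sequence does not virtually split}, arXiv:1804.11235.
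\bibitem{dgms} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).
\bibitem{durfee_saito} A.~Durfee and M.~Saito, \emph{Mixed Hodge structures on the intersection cohomology of links}, Compositio Math. 76 (1990).
\bibitem{gai1} A.~Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.
\bibitem{gai2} A.~Gaifullin, \emph{Finite generation of the second homology group of the genus three Torelli group}, arXiv:2611.20353.
\bibitem{gm} W.~Goldman and J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).
\bibitem{smt} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem{hain_inf} R.~Hain, \emph{Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. 10 (1997).
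\bibitem{hain_hodge} R.~Hain, \emph{The Hodge de Rham theory of relative Malcev completion}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{hain_g3} R.~Hain, \emph{Genus 3 mapping class groups are not K\"ahler}, J. Topol. 8 (2015).
\bibitem{hain_modular} R.~Hain, \emph{The Hodge--de Rham theory of modular groups}, in: Recent advances in Hodge theory, Cambridge Univ. Press, 2016.
\bibitem{kabanov} A.~Kabanov, \emph{The second cohomology with symplectic coefficients of the moduli space of smooth projective curves}, Compositio Math. 110 (1998).
\bibitem{lw} M.~Luo and T.~Watanabe, \emph{On the Birman exact sequence of the subgroups of the mapping class group of genus three}, arXiv preprint, 2025.
\bibitem{namikawa} Y.~Namikawa, \emph{On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform}, Nagoya Math. J. 52 (1973).
\bibitem{pridham} J.~Pridham, \emph{The pro-unipotent radical of the pro-algebraic fundamental group of a compact K\"ahler manifold}, Ann. Fac. Sci. Toulouse Math. 16 (2007).
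\bibitem{putman} A.~Putman, \emph{A note on the abelianizations of finite-index subgroups of the mapping class group}, Proc. Amer. Math. Soc. 138 (2010).
\bibitem{saito_mhp} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem{saito_mhm} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem{schmid} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{simpson} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem{veliche} R.~Veliche, \emph{Genus 2 mapping class groups are not K\"ahler}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{wat} T.~Watanabe, \emph{On the sections of universal hyperelliptic curves}, arXiv:1609.04124.
\end{thebibliography}

\end{document}
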